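\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Conservation laws for Boltzmann equation]{Conservation laws for Boltzmann equation with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Renormalized solutions of the Boltzmann equation exist for arbitrarily large data, but they are not known to obey the local conservation laws of momentum and energy. We establish these laws for planar and for spherically symmetric flows. The results hold for the inverse power potentials $r^{-(p-1)}$ with $p\ge 7/3$, with or without angular cutoff, and with no truncation of the kinetic factor. The main tool is a coercivity estimate for the collision operator tested against anisotropic weights. As a first application, planar flows on the line conserve energy and propagate every moment of order less than three. They satisfy all five local laws if the moment of order $5/2$ is initially finite. As a second application, spherically symmetric flows in $\R^3$ satisfy the local momentum law everywhere. Away from the centre they gain a third moment and satisfy the local energy law.
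\end{abstract}

\maketitle
\tableofcontents

\noindent{\sl Keywords:} Boltzmann equation, long-range interactions, renormalized solutions, local conservation laws, Bony functional, Povzner inequality.

\vskip 0.2cm
\noindent{\sl AMS Subject Classification (2020):} 35Q20, 76P05, 82C40.

\section{Introduction}
This paper concerns large solutions of the Boltzmann equation
\begin{equation}\label{bol}
\pa_tf+v\cdot\na_xf=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
for a density $f(t,x,v)\ge0$ of particles with position $x$ and velocity $v\in\R^3$. General references are \cite{cip,vi2}. The collision operator is
\[
Q(f,f)=\int_{\R^3}\int_{\Sp}B(v-v_*,\sigma)(f'_*f'-f_*f)\,d\sigma dv_*,
\]
where $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Since $1$, $v$ and $|v|^2$ are collision invariants, one obtains formally
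\begin{align}
\pa_t\int f\,dv+\na_x\cdot\int vf\,dv&=0,\label{mass}\\
\pa_t\int vf\,dv+\na_x\cdot\int v\otimes vf\,dv&=0,\label{mom}\\
\pa_t\int |v|^2f\,dv+\na_x\cdot\int v|v|^2f\,dv&=0.\label{ener}
\end{align}
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. After the usual symmetrization, $B$ vanishes for $\theta>\pi/2$. We work under the following hypothesis.

{\bf Assumption A}
\begin{itemize}
\item $B(v-v_*,\sigma)=|v-v_*|^\gamma b(\cos\theta)$ with $-2\le\gamma<1$.
\item The function $b\ge0$ is continuous for $0<\theta\le\pi/2$ and is not identically zero.
\item Either $b$ is integrable on $\Sp$ (Grad's cutoff), or
\[
K\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le K^{-1}\theta^{-1-2s},\qquad K>0,\quad 0<s<1,\quad\gamma+2s<2.
\]
\end{itemize}
The potential $r^{-(p-1)}$ has $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$, so it is covered when $p\ge\frac73$. This includes all hard, Maxwellian and moderately soft inverse power laws, and some of the very soft ones.

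We first recall the regularity theory. Chen and He \cite{ch} proved upper and lower bounds for $Q$ in weighted fractional Sobolev spaces. They deduced that a solution with five derivatives, all moments and no vacuum becomes smooth. For $0\le\gamma+2s\le2$, Imbert and Silvestre \cite{is} reduced such hypotheses to pointwise bounds on the mass, energy and entropy densities. In the homogeneous case, Imbert, Silvestre and Villani \cite{isv} obtained global smooth solutions for very soft potentials. In the inhomogeneous case, spherically symmetric solutions which implode in finite time are now known for $\sqrt3<\gamma\le2$, both with cutoff \cite{jswzz} and without it \cite{cgjsy}; see also \cite{bcgjvy}. For inverse power laws, neither global regularity nor blow-up from smooth rapidly decaying data is known.

For general large data one therefore relies on the renormalized solutions of DiPerna and Lions \cite{dl} and, without cutoff, of Alexandre and Villani \cite{av}. They require only
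\begin{equation}\label{data}
f_0\ge0,\qquad\iint f_0\,(1+|x|^2+|v|^2+|\log f_0|)\,dxdv<\infty .
\end{equation}
These solutions satisfy \eqref{mass}. Whether they satisfy \eqref{mom} and \eqref{ener} is a long-standing question, see \cite{vi2}, and it has been a basic obstacle in the study of hydrodynamic limits \cite{gsr}. Lions and Masmoudi \cite{lm} obtained \eqref{mom} up to a matrix-valued defect measure, and the flux in \eqref{ener} is not even known to be locally integrable. The recent preprint \cite{oa} gives two locally conservative hard-sphere solutions with one specially designed datum.

More is known in one space dimension, thanks to the interaction functional of Bony \cite{bo}. Cercignani \cite{ce1,ce2,ce3} used it to obtain weak solutions which conserve the total energy. He treated kernels truncated at small relative speed, and Maxwell molecules with or without cutoff. For cutoff kernels which vanish at zero relative speed, strong solutions and pointwise bounds were obtained by Biryuk, Craig and Panferov \cite{bcp}, Wynter \cite{wy} and, for hard spheres, Zhu \cite{zhu}.

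The difficulty with \eqref{mom} and \eqref{ener} is a lack of moments. For the BGK model, Perthame \cite{pe} gained a third moment locally in space by a multiplier argument; see also \cite{lp}. His multiplier is not a collision invariant. For the Boltzmann equation it produces the integral of $ff_*|v-v_*|^{2+\gamma}$, which is quadratic in $f$ at a single point $x$. Bony's functional controls only $ff_*((v-v_*)\cdot e)^2$, where $e$ is the direction in which the flow varies. It thus misses the pairs with $v-v_*$ nearly orthogonal to $e$. It also misses a factor $|v-v_*|^\gamma$, at large speeds if $\gamma>0$ and at small speeds if $\gamma<0$.

We recover the first kind of pairs from the collision operator itself. We construct weights which \emph{decrease} in every such collision, on average over the azimuth. The factor $|v-v_*|^\gamma$ is recovered at large speeds by a weighted Bony functional, whose errors are of lower order because $\gamma<1$. At small speeds it is recovered from the entropy dissipation.

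Our first result is for planar flows. Here $f$ depends on the position only through its first coordinate, again denoted by $x$, which ranges over $\Omega=\R$ or $\Omega=\TT=\R/\mathbb Z$. The velocity remains three-dimensional, and no symmetry in $v$ is assumed.

\begin{thm}\label{planar}
Let Assumption A hold, and suppose that $\Omega=\R$, or that $\Omega=\TT$ and $\gamma\le0$. For every $f_0$ satisfying \eqref{data}, equation \eqref{bol} has a global renormalized solution with the following properties.
\begin{enumerate}
\item The laws \eqref{mass} and \eqref{mom} hold in the sense of distributions, and $\iint f(t)|v|^2dxdv=\iint f_0|v|^2dxdv$ for all $t\ge0$.
\item If $\la v\ra^\kappa f_0\in L^1$ for some $\kappa\in[2,3)$, then for all $T>0$,
\begin{equation}\label{m1}
\sup_{t\le T}\iint f(t)\la v\ra^\kappa dxdv\le C_T .
\end{equation}
If moreover $\Omega=\R$, then
\begin{equation}\label{m2}
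\sup_{x_0}\int_0^T\!\!\iint\frac{f\,v_1^2\la v\ra^{\kappa-1}}{1+(x-x_0)^2}\,dxdvdt\le C_T .
\end{equation}
\item If $\Omega=\R$ and $\la v\ra^{5/2}f_0\in L^1$, then $v_1|v|^2f$ is integrable locally in $(t,x)$, and \eqref{ener} holds in the sense of distributions.
\item If $\Omega=\R$ and $\gamma\ge0$, then $C_T$ is independent of $T$. As $t\to\infty$, the marginal $\int f(t)dx$ converges weakly to a measure with the same mass, momentum and energy as $f_0$, and $\iint f(t)\,|x/t-v_1|^2dxdv\to0$.
\end{enumerate}
\end{thm}

The second result is for three-dimensional flows of finite mass. We call $f$ spherically symmetric if $f(Ox,Ov)=f(x,v)$ for all $O\in SO(3)$.

\begin{thm}\label{spher}
Let Assumption A hold. Let $f_0$ be spherically symmetric on $\R^3\times\R^3$, satisfy \eqref{data}, and suppose that $|x\times v|^2f_0\in L^1$. Then \eqref{bol} has a global spherically symmetric renormalized solution with the following properties.
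\begin{enumerate}
\item The laws \eqref{mass} and \eqref{mom} hold in $\mathcal D'((0,\infty)\times\R^3)$.
\item For all $T>0$ and all compact $\mathcal K\subset\R^3\setminus\{0\}$,
\begin{equation}\label{third}
\int_0^T\!\!\int_{\mathcal K}\int f\,|v|^3\,dvdxdt<\infty .
\end{equation}
\item The law \eqref{ener} holds in $\mathcal D'((0,\infty)\times(\R^3\setminus\{0\}))$.
\end{enumerate}
\end{thm}

\begin{rmk}
No smallness, regularity or boundedness is assumed. Both theorems apply to every solution produced by the standard approximation, which is recalled in Section 2.1. We make no claim about renormalized solutions obtained in other ways.
\end{rmk}

\begin{rmk}
The theorems do not settle the regularity problem, nor the conservation problem without symmetry. Theorem \ref{spher} leaves open a loss of energy at the centre. The ranges $\gamma<-2$ and $\gamma\ge1$, and hard potentials on $\TT$, are not covered. The defect measure in the renormalized inequality of \cite{av}, which is the subject of \cite{ln}, is a different object from that of \cite{lm} and is not studied here.
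\end{rmk}

The closest earlier work is Cercignani's. For $\gamma=0$, the conservation of total energy in Theorem \ref{planar} goes back to \cite{ce2,ce3}. So does the idea of using the relaxation of $v_1^2$ to pass from one component of the relative velocity to all three. Writing the weak form of $Q$ through the entropy dissipation is Villani's device \cite{vi1}. To our knowledge, the following are new:
\begin{itemize}
\item the treatment of untruncated kernels with $\gamma\ne0$;
\item the anisotropic version of Povzner's inequality \cite{po}, and the resulting propagation of moments;
\item the local energy law for inverse power potentials with large data;
\item all of Theorem \ref{spher}, where the interaction estimate degenerates at the origin and a weight which is monotone along free streaming is needed.
\end{itemize}

Section 2 contains the upper bound on the collision operator, and Section 3 the coercivity estimate. Theorems \ref{planar} and \ref{spher} are proved in Sections 4 and 5. The appendix derives an inequality on the circle which is used in Section 3.

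\medskip
We end with notation. We write $\la v\ra=(1+|v|^2)^{1/2}$, $u_+=\max(u,0)$, $z=v-v_*$ and
\[
m_\kappa(t)=\iint f(t)\la v\ra^\kappa dxdv,\qquad\lambda=\int_{\Sp}b(\cos\theta)\sin^2\theta\,d\sigma\in(0,\infty).
\]
The constants in $\lesssim$ and $\sim$ may depend on $\gamma$, $b$, $\kappa$, the mass and the energy. The constant $C_T$ may also depend on $T$ and on the other integrals of $f_0$ assumed finite. No constant depends on the regularization. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\section{Upper bound on the collision operator}
In this section we split the collision integral into integrals over spheres. We then bound the contribution of each sphere by a single quantity $\fc$. The rest of the paper is devoted to the integrability of $\fc$ in space and time.

\subsection{The regularized equation}
Take $\Phi_n\in C_c^\infty((0,\infty))$ with $0\le\Phi_n(r)\le r^\gamma$. Take $b_n$ smooth, supported in $0<\theta<\pi/2$, with $0\le b_n\le b$ and $\int b_n\sin^2\theta\,d\sigma\ge\lambda/4$. Let $Q_n$ be the operator with kernel $\Phi_n(|z|)b_n(\cos\theta)$, and consider
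\begin{equation}\label{reg}
\pa_tf+v\cdot\na_xf=a\,Q_n(f,f),\qquad a(t,x)=\Big(1+\frac1n\int f\,dv\Big)^{-1}.
\end{equation}
We use the following results.
\begin{enumerate}
\item[(i)] (\cite{dl}, \cite[Chapter 5]{cip}.) Let the datum be a positive Schwartz function whose logarithm grows at most polynomially. Then \eqref{reg} has a unique positive solution in $C^1([0,\infty);\mathcal S)$. It satisfies \eqref{mass}--\eqref{ener} and the $H$-theorem. Its second moment in $x$, its entropy and its total entropy dissipation on $[0,T]$ are bounded in terms of $T$ and the integral in \eqref{data}.
\item[(ii)] (\cite{dl,dl2}.) Let $b$ be integrable, and let $\Phi_n\to r^\gamma$ and $b_n\to b$ a.e. Let the data converge to $f_0$ in $L^1((1+|x|^2+|v|^2)dxdv)$, with convergent entropies. Then a subsequence of the solutions converges weakly in $L^1$, on bounded time intervals, to a renormalized solution of \eqref{bol} satisfying the entropy inequality.
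\item[(iii)] (\cite{av}.) Let $b$ be singular as in Assumption A, and let $f^j$ be solutions given by (ii) for $\min(b,j)$. Then a subsequence converges in $L^1$, on bounded time intervals, to a renormalized solution with defect measure. This means that the mass is conserved and that $(\pa_t+v\cdot\na_x)\beta(f)\ge\beta'(f)Q(f,f)$, in the sense of \cite{av}, for smooth concave $\beta$ with $\beta(0)=0$ and $0<\beta'(f)\le C/(1+f)$.
\end{enumerate}
In both cases $f\in C([0,\infty);\mathcal D')$. These results are stated for $x\in\R^3$. Their compactness arguments are local in $x$ and apply equally to planar flows.

We choose the approximate data with the symmetry of $f_0$, and convergent in $L^1$ with each additional weight assumed on $f_0$. By uniqueness, \eqref{reg} preserves the symmetry. Every estimate which we pass to the limit is linear in $f$. It is either an upper bound for the integral of $f$ against a nonnegative weight, or an inequality involving bounded weights only. Such estimates survive the one or two weak limits above. Those stated at fixed time pass for a.e.\ $t$, and then for all $t$ by continuity in time.

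From now on, $f$ is a solution of \eqref{reg} unless stated otherwise.

\subsection{Collision spheres}
Write $v=c+rk/2$ and $v_*=c-rk/2$ with $k\in\Sp$, so that $z=rk$ and $dvdv_*=r^2dr\,dc\,dk$. A collision changes only $k$. We call $(t,x,c,r)$ a \emph{sphere}, and equip the set of spheres with $0\le t\le T$ with the measure $d\mu=r^2dr\,dc\,dx\,dt$. The \emph{ball} of a sphere is $\{\xi:|\xi-c|\le r/2\}$. On a sphere, set
\begin{gather*}
F(k)=ff_*,\qquad\alpha=a\,\Phi_n(r)\le r^\gamma,\\
V^2=1+|c|^2+\frac{r^2}4=1+\frac{|v|^2+|v_*|^2}2 .
\end{gather*}
Then $\la r\ra\le2V$, and $\la\xi\ra\le2V$ on the ball. For a function $\varphi$ of the velocity, put
\begin{gather*}
\tilde\varphi(k)=\varphi(c+rk/2)+\varphi(c-rk/2),\\
\mathcal L\tilde\varphi(k)=\int_{\Sp}b_n(k\cdot\sigma)\big(\tilde\varphi(\sigma)-\tilde\varphi(k)\big)d\sigma,\qquad
I(\varphi)=\frac\alpha2\int_{\Sp}F\,\mathcal L\tilde\varphi\,dk .
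\end{gather*}
The weak form of $Q_n$ reads $\int_0^T\!\iint aQ_n(f,f)\varphi=\int I(\varphi)d\mu$. Hence
\begin{equation}\label{weak}
\Big[\iint f\varphi\,dxdv\Big]_0^T=\int_0^T\!\!\iint f\,(\pa_t+v\cdot\na_x)\varphi\,dxdvdt+\int I(\varphi)\,d\mu
\end{equation}
for test functions $\varphi(t,x,v)$ of polynomial growth.

Let $e=e_1$ for planar flows and $e=x/|x|$ for spherical ones. Define
\begin{gather*}
\fm=\int_{\Sp}F\,r^2dk,\qquad\fj=\int_{\Sp}F\,(z\cdot e)^2dk,\\
\fd=\iint b_n(k\cdot\sigma)\big(\sqrt{F(\sigma)}-\sqrt{F(k)}\big)^2d\sigma dk .
\end{gather*}
The $H$-theorem and the inequality $(A-B)\log(A/B)\ge4(\sqrt A-\sqrt B)^2$ give
\begin{equation}\label{H}
\int\alpha\fd\,d\mu\le C_T .
\end{equation}
We call a sphere \emph{small} if $\gamma<0$ and $r<1/2$. In particular there are no small spheres when $\gamma\ge0$. Finally, let
\[
\fc=\alpha\min\{\fm,\ r\sqrt{\fd\fm}\}\ \text{ on small spheres},\qquad\fc=\alpha\fm\ \text{ on the others}.
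\]

\begin{thm}\label{ub}
Let $\varphi\in C^{1,1}$ satisfy $|\na^2\varphi-\nu\,\mathrm{Id}|\le M$ on the ball of a sphere, for some constant $\nu$. Then
\[
|I(\varphi)|\lesssim M\fc .
\]
\end{thm}

Only the traceless part of the Hessian matters, and no lower order derivative appears. The second expression in $\fc$ gains a power of $r$ at the price of the entropy dissipation. This is what allows negative $\gamma$.

\medskip\noindent{\bf Proof:}
Since $|v|^2$ is a collision invariant, we may assume $\nu=0$. The function $g(y)=\varphi(c+y)+\varphi(c-y)$ is even, so $|\na^2g|\le2M$ and $|\na g|\le Mr$ for $|y|\le r/2$. Put $y=rk/2$ and $y'=r\sigma/2$. Then $|y'-y|=r\sin\frac\theta2$. Denote by a bar the average over the azimuth of $\sigma$ around $k$, so that $\overline{y'}=y\cos\theta$. By Taylor's formula and $\theta\le\pi/2$,
\begin{equation}\label{taylor}
\begin{aligned}
|\tilde\varphi(\sigma)-\tilde\varphi(k)|&\le Mr^2\sin\theta,\\
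\big|\overline{\tilde\varphi(\sigma)}-\tilde\varphi(k)\big|&\le2Mr^2\sin^2\tfrac\theta2\le Mr^2\sin^2\theta .
\end{aligned}
\end{equation}
The second bound gives $|I(\varphi)|\le\lambda M\alpha\fm$. By the symmetry in $(k,\sigma)$, we also have
\[
I(\varphi)=-\frac\alpha4\iint b_n\,\big(F(\sigma)-F(k)\big)\big(\tilde\varphi(\sigma)-\tilde\varphi(k)\big)d\sigma dk .
\]
Factor the difference of the values of $F$ as a difference of squares. The Cauchy--Schwarz inequality and the first bound in \eqref{taylor} then give
\[
|I(\varphi)|\lesssim\alpha Mr^2\Big(\fd\int F\,dk\Big)^{1/2}=M\alpha r\sqrt{\fd\fm}.
\]
The two bounds together prove the theorem.\ef

The following consequence says that little energy is exchanged across a long range of speeds. For $L\ge1$, let
\[
\varphi_L(v)=|v|^2\chi\big(L^{-1}\log\la v\ra\big),\qquad E_L(v)=|v|^2-\varphi_L(v).
\]
The function $E_L$ has compact support and increases to $|v|^2$ as $L\to\infty$.

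\begin{col}\label{tail}
There are numbers $\varepsilon_L\to0$, depending only on $b$, such that $|I(\varphi_L)|=|I(E_L)|\le\varepsilon_L\fc$ on every sphere.
\end{col}

\noindent{\bf Proof:}
We have $\na^2\varphi_L=2\chi(L^{-1}\log\la v\ra)\,\mathrm{Id}+O(L^{-1})$. Put $\nu=2\chi(L^{-1}\log V)$.

If $r\le V/2$, then $V/2\le\la\xi\ra\le2V$ on the ball. Theorem \ref{ub} then applies with $M\lesssim L^{-1}$.

If $r>V/2$, the sphere is not small. On the ball, the function $\psi(\xi)=\varphi_L(\xi)-\nu|\xi|^2/2$ satisfies
\[
|\na^2\psi|\lesssim1,\qquad|\psi(\xi)|\lesssim L^{-1}|\xi|^2\,\big|\log(\la\xi\ra/V)\big|\lesssim L^{-1}r^2 .
\]
Combining these bounds with \eqref{taylor}, we get
\[
|\mathcal L\tilde\varphi_L|=|\mathcal L\tilde\psi|\lesssim r^2\int_{\Sp}b\,\min\{\sin^2\theta,L^{-1}\}\,d\sigma .
\]
The last integral tends to zero by dominated convergence.\ef

\section{Coercivity estimate for the collision operator}
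The quantity $\fj$ is the one controlled by interaction functionals. We now show that a suitable weight $P$ converts a bound on $\fj$ into a bound on $\fc$.

\begin{thm}\label{coc}
Fix $c_1,C_1>0$. Suppose that, on a given sphere and for some $\Theta>0$, the function $P\in C^{1,1}$ satisfies $|\na^2P|\le C_1\Theta$ on the ball, and
\begin{equation}\label{hyp}
\mathcal L\tilde P(k)\le\Theta\big(-c_1r^2+C_1(z\cdot e)^2\big)\qquad\text{for all }k\in\Sp .
\end{equation}
Then there are $c_2,C_2>0$, depending only on $c_1,C_1,\gamma,\lambda$, such that
\begin{equation}\label{coer}
I(P)+c_2\Theta\fc\le C_2\Big(\Theta\la r\ra^\gamma\fj+\one_{\rm small}\,\big(\alpha\fd+\Theta^2\fj\big)\Big).
\end{equation}
\end{thm}

Two features of \eqref{coer} are needed later. The singularity of $r^\gamma$ has disappeared, and the entropy dissipation carries no weight.

\medskip\noindent{\bf Proof:}
By \eqref{hyp}, we have $I(P)\le\frac12\alpha\Theta(-c_1\fm+C_1\fj)$.

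{\bf Case 1: the sphere is not small.} Then $\fc=\alpha\fm$ and $\alpha\lesssim\la r\ra^\gamma$, so \eqref{coer} follows.

{\bf Case 2: the sphere is small and $2C_1\fj\le c_1\fm$.} Then $I(P)\le-\frac{c_1}4\Theta\alpha\fm\le-\frac{c_1}4\Theta\fc$.

{\bf Case 3: the sphere is small and $2C_1\fj>c_1\fm$.} Since $\gamma\ge-2$, we have $\alpha r^2\le1$. By Theorem \ref{ub},
\[
|I(P)|+\Theta\fc\lesssim\Theta\alpha r\sqrt{\fd\fj}=\sqrt{\alpha\fd}\,\sqrt{\alpha r^2\Theta^2\fj}\le\alpha\fd+\Theta^2\fj .
\]
This covers all cases.\ef

We construct two such weights. The first is for planar flows.

\begin{lem}\label{pov}
Let $2\le\kappa<3$, and choose $\epsilon\in(0,1)$ with $\vartheta:=1-\frac12(\kappa-1)(1+\epsilon)>0$. Then
\[
P(v)=(1+\epsilon v_1^2+v_2^2+v_3^2)^{\kappa/2}
\]
satisfies the hypotheses of Theorem \ref{coc} on every sphere, with $e=e_1$ and $\Theta=V^{\kappa-2}$.
\end{lem}

\noindent{\bf Proof:}
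The bound on $\na^2P$ is clear. Let $(\cdot,\cdot)_\epsilon$ be the scalar product on $\R^3$ with $|y|_\epsilon^2=\epsilon y_1^2+y_2^2+y_3^2$. Then $P(v)$ is the $\kappa$-th power of the norm of $(1,v)$ in $\R\oplus(\R^3,|\cdot|_\epsilon)$. Set
\[
q=\frac\kappa2,\qquad A=1+|c|_\epsilon^2+\frac{r^2}4|k|_\epsilon^2,\qquad D=r\,(c,k)_\epsilon .
\]
Then $A\sim V^2$, $|D|\le A$ and $\tilde P(k)=(A+D)^q+(A-D)^q$.

Write $\sigma=k\cos\theta+\omega\sin\theta$, where $\omega$ runs over the unit circle orthogonal to $k$. Apply Proposition \ref{circle} of the appendix to
\[
Y_\pm=\Big(1,\ c\pm\frac r2k\cos\theta\Big),\qquad Z_\pm=\pm\Big(0,\ \frac r2\omega\sin\theta\Big).
\]
This gives $\overline{\tilde P(\sigma)}\le G(\tau)$, where
\[
G(y)=\sum_\pm(A\pm D\cos\theta+y)^q,\qquad
\tau=\frac{r^2}4\sin^2\theta\,\Big((\kappa-1)\overline{|\omega|_\epsilon^2}-|k|_\epsilon^2\Big).
\]
Both terms raised to the power $q$ are nonnegative at $y=0$ and at $y=\tau$. Now
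\[
\overline{|\omega|^2_\epsilon}=\tfrac12(1+\epsilon)+\tfrac12(1-\epsilon)k_1^2,\qquad|k|_\epsilon^2=1-(1-\epsilon)k_1^2 ,
\]
and therefore
\[
-\frac A2\le\tau\le\frac14\sin^2\theta\,(-\vartheta r^2+2z_1^2)\le2V^2 .
\]
For $y$ between $0$ and $\tau$, the larger of the two numbers $A\pm D\cos\theta+y$ is comparable with $V^2$. Hence $G'(y)\sim V^{\kappa-2}$. By convexity, $G(0)\le\tilde P(k)$. The mean value theorem thus gives
\[
\overline{\tilde P(\sigma)}-\tilde P(k)\le G(\tau)-G(0)\le\sin^2\theta\;V^{\kappa-2}\,(-c'r^2+C'z_1^2),
\]
with $c',C'>0$ depending only on $\kappa$ and $\epsilon$. Integration against $b_n\,d\sigma$ gives \eqref{hyp}.\ef

\begin{rmk}
The lemma fails for $\kappa\ge3$. Take $c$ large and parallel to $e_2$, take $k=e_3$, and let $r$ be small. Then $\mathcal L\tilde P$ has the sign of $(\Delta P-3\pa_3^2P)(c)$, which is that of $\kappa-3+\epsilon$.
\end{rmk}

For spherical flows the weight depends on $x$, so it must also behave well under free streaming. Let
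\[
\varrho=|x|,\qquad u=v\cdot e,\qquad v_\perp=v-ue,\qquad\mathcal T=v\cdot\na_x .
\]
Then
\begin{equation}\label{flow}
\mathcal T\varrho=u,\qquad\mathcal Tu=\frac{|v_\perp|^2}\varrho,\qquad\mathcal T|x\times v|^2=0,\qquad|x\times v|=\varrho|v_\perp| .
\end{equation}
We introduce
\[
N=\frac2{1-\gamma_+},\qquad\ell=\frac\varrho{\la\varrho\ra},\qquad\zeta=\ell^{N+2},\qquad\Gamma=\varrho^2\ell^N .
\]
Note that $\zeta\le\Gamma\le\varrho^2$. The derivative $\zeta'=d\zeta/d\varrho$ is bounded, and positive for $\varrho>0$.

\begin{lem}\label{rad}
The function
\[
P(x,v)=\ell^N|x\times v|^2-\frac N2\,\zeta\,u_+^2
\]
satisfies $\mathcal TP\le0$. It also satisfies the hypotheses of Theorem \ref{coc} on every sphere, with $e=x/|x|$ and $\Theta=\Gamma$.
\end{lem}

\noindent{\bf Proof:}
Since $\ell'/\ell=\varrho^{-1}\la\varrho\ra^{-2}$, we have $\varrho^2(\ell^N)'=N\zeta/\varrho$. By \eqref{flow},
\[
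\mathcal TP=N\zeta\,(u-u_+)\frac{|v_\perp|^2}\varrho-\frac N2\zeta'u_+^3\le0 .
\]
Clearly $|\na_v^2P|\lesssim\Gamma$. It remains to check \eqref{hyp}.

For $\varphi=|x\times v|^2=\varrho^2(|v|^2-u^2)$, the identity
\[
\overline{(\sigma\cdot e)^2}-(k\cdot e)^2=\tfrac12\sin^2\theta\,\big(1-3(k\cdot e)^2\big)
\]
gives
\[
\overline{\tilde\varphi(\sigma)}-\tilde\varphi(k)=-\frac{\varrho^2}4\sin^2\theta\,\big(r^2-3(z\cdot e)^2\big).
\]
For $\varphi=u_+^2$, we have $\tilde\varphi(k)=g(y)$ with $y=z\cdot e/2$ and $g(y)=(c\cdot e+y)_+^2+(c\cdot e-y)_+^2$. The function $g$ is convex, and $|g'(y)|\le4|y|$. By Jensen's inequality,
\[
\overline{\tilde\varphi(\sigma)}-\tilde\varphi(k)\ge g(y\cos\theta)-g(y)\ge-(1-\cos\theta)(z\cdot e)^2\ge-\sin^2\theta\,(z\cdot e)^2 .
\]
Since $\zeta\le\Gamma$, these two computations give \eqref{hyp}.\ef

\section{Conservation laws for planar flows}
Throughout this section $\Omega$ and $\gamma$ are as in Theorem \ref{planar}. The theorem rests on the following estimate for \eqref{reg}.

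\begin{prop}\label{propP}
Let $2\le\kappa<3$ and $\delta=\kappa-2$. Then
\[
X(T):=\sup_{t\le T}m_\kappa(t)+\int V^\delta\fc\,d\mu\le C_T .
\]
If $\Omega=\R$ and $\gamma\ge0$, the bound is independent of $T$.
\end{prop}

\noindent{\bf Proof:}
The quantity $X(T)$ is finite because $f$ is a Schwartz function.

\medskip\noindent{\bf Step 1: Reduction to $\fj$.}
Use \eqref{weak} with the weight $P\sim\la v\ra^\kappa$ of Lemma \ref{pov}. By Theorem \ref{coc} and \eqref{H},
\begin{equation}\label{p1}
X(T)\lesssim m_\kappa(0)+\one_{\gamma<0}\,C_T+\int W\fj\,d\mu,
\end{equation}
where $W=V^\delta\la z\ra^\gamma+V^{2\delta}\la z\ra^{-2}$.

\medskip\noindent{\bf Step 2: The interaction functional.}
Let $S(x)=\frac12\operatorname{sgn}x$ if $\Omega=\R$, and $S(x)=\frac12-x$ for $0<x<1$ if $\Omega=\TT$. Thus $S$ is odd and bounded, and $S'=\delta_0-\one_{\Omega=\TT}$. For a smooth symmetric weight $w(v,v_*)\ge0$ of polynomial growth, set
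\[
\mathcal B(t)=\int S(x-y)\,z_1w\,f(t,x,v)f(t,y,v_*)\,dxdydvdv_* .
\]
Differentiate in time and use \eqref{reg}. The two collision terms are equal by symmetry, and we find
\begin{equation}\label{bony}
\begin{aligned}
\int_0^T\!\!\int_\Omega\iint z_1^2w\,ff_*\,dvdv_*dxdt={}&\mathcal B(T)-\mathcal B(0)-2\int I(\varphi)\,d\mu\\
&+\one_{\Omega=\TT}\int_0^T\!\!\int z_1^2w\,f(t,x,v)f(t,y,v_*),
\end{aligned}
\end{equation}
where
\[
\varphi(t,x,v)=\iint S(x-y)\,z_1w\,f(t,y,v_*)\,dydv_* .
\]
For $w=1$ the function $\varphi$ is affine in $v$, so $I(\varphi)=0$. We obtain Bony's estimate
\begin{equation}\label{p2}
\int\fj\,d\mu\lesssim1+\one_{\Omega=\TT}\,T .
\end{equation}

\medskip\noindent{\bf Step 3: Large velocities.}
Take $w=W\chi(V/R)$ with $R\ge1$, and let $\eta=\min\{1-\gamma,1-\delta\}>0$. We bound the three terms on the right of \eqref{bony}.

Since $V\gtrsim\la z\ra$, each derivative in $v$ gains a factor $\la z\ra^{-1}$. Hence
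\[
|\na_v^2(z_1w)|\lesssim\one_{V\ge R}\big(V^\delta\la z\ra^{\gamma-1}+V^{2\delta}\la z\ra^{-3}\big).
\]
We use $V\lesssim\la z\ra\la v_*\ra$ and $V\lesssim\la v\ra\la v_*\ra$. On $\{V\ge R\}$ they give
\begin{align*}
V^\delta\la z\ra^{\gamma-1}&\le V^\delta\la z\ra^{-\eta}\lesssim R^{-\eta}\la v\ra^\delta\la v_*\ra^{\delta+\eta},\\
V^{2\delta}\la z\ra^{-3}&\lesssim V^{2\delta-2}\la v_*\ra^2\le R^{-\eta}\la v_*\ra^2 .
\end{align*}
As the energy is bounded, $|\na_v^2\varphi|\lesssim R^{-\eta}\la v\ra^\delta$. Theorem \ref{ub} then gives
\[
\int|I(\varphi)|\,d\mu\lesssim R^{-\eta}X(T).
\]
Next,
\[
|z_1w|\lesssim\one_{V\ge R}\big(V^\delta\la z\ra^{1+\gamma}+V^{2\delta}\big)\lesssim\one_{V\ge R}V^{\kappa-\eta},
\]
so $|\mathcal B(t)|\lesssim R^{-\eta}m_\kappa(t)$. Finally, on the torus we have $\gamma\le0$, and therefore $z_1^2w\lesssim V^\kappa$. The last term of \eqref{bony} is thus $\lesssim\int_0^Tm_\kappa\,dt$.

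Since $W\lesssim R^2$ where $V\le2R$, we conclude from \eqref{bony} and \eqref{p2} that
\[
\int W\fj\,d\mu\lesssim R^2(1+\one_{\Omega=\TT}\,T)+R^{-\eta}X(T)+\one_{\Omega=\TT}\int_0^TX(t)\,dt .
\]
Insert this in \eqref{p1}, and fix $R$ so large that the term $R^{-\eta}X(T)$ is absorbed. If $\Omega=\TT$, conclude by Gronwall's lemma. If $\Omega=\R$ and $\gamma\ge0$, no constant depends on $T$.\ef

\noindent{\bf Proof of Theorem \ref{planar}:}
We write $f_n$ for the solutions of \eqref{reg}, and $f$ for a limit as in Section 2.1.

\medskip\noindent{\bf Step 1: Momentum and total energy.}
Combine \eqref{weak}, Corollary \ref{tail} and Proposition \ref{propP} with $\kappa=2$. For $t\le T$,
\begin{equation}\label{tight}
\iint f_n(t)\varphi_L\,dxdv\le\iint f_n(0)\varphi_L\,dxdv+C_T\varepsilon_L .
\end{equation}
The right side tends to zero as $L\to\infty$, uniformly in $n$. So the energy carried by large velocities is uniformly small, and the same holds for the intermediate limits $f^j$. We may therefore pass to the limit in \eqref{mass}, in \eqref{mom} and in the conservation of the total energy. This proves (1).

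\medskip\noindent{\bf Step 2: Moments.}
Estimate \eqref{m1} is contained in Proposition \ref{propP}. For \eqref{m2}, use \eqref{weak} with Perthame's multiplier
\[
\varphi=\arctan(x-x_0)\,v_1\la v\ra^{\kappa-1}.
\]
We have $|\varphi|\lesssim\la v\ra^\kappa$ and $|\na^2_v\varphi|\lesssim\la v\ra^\delta$. By Theorem \ref{ub}, the integral in \eqref{m2} for $f_n$ is $\lesssim X(T)$. This proves (2).

\medskip\noindent{\bf Step 3: The local energy law.}
Take $\kappa=5/2$. Since
\[
|v_1||v|^2\le v_1^2\la v\ra^{3/2}+\la v\ra^{5/2},
\]
the energy flux of $f$ is locally integrable by \eqref{m1} and \eqref{m2}. Let $\psi\in C_c^\infty((0,T)\times\R)$. By \eqref{weak} and Corollary \ref{tail},
\begin{equation}\label{loc}
\Big|\iiint f_n\,E_L\,(\pa_t+v\cdot\na_x)\psi\,dxdvdt\Big|\le\varepsilon_L\int|\psi|\,\fc\,d\mu\le C_{\psi}\,\varepsilon_L .
\end{equation}
For fixed $L$ the weight is bounded, so $f$ satisfies the same bound. Letting $L\to\infty$, we obtain \eqref{ener} by dominated convergence. This proves (3).

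\medskip\noindent{\bf Step 4: Large times.}
Let $\Omega=\R$ and $\gamma\ge0$. All the bounds above are then independent of $T$. Let $\varphi(v)$ have bounded Hessian. By Theorem \ref{ub}, the total variation of $t\mapsto\iint f_n(t)\varphi$ on $[0,\infty)$ is at most $C\|\na^2\varphi\|_\infty$. By \eqref{tight}, this bound passes to the continuous function $t\mapsto\iint f(t)\varphi$, which therefore has a limit at infinity. Hence $\int f(t)dx$ converges weakly. Since \eqref{tight} is uniform in $t$, no mass, momentum or energy is lost.

The function $(x-tv_1)^2$ is constant along free streaming, and differs from $t^2v_1^2$ by a collision invariant. With $J_n(t)=\iint f_n(t)v_1^2$, it follows that
\[
\frac d{dt}\iint f_n\,(x-tv_1)^2=t^2J_n'(t).
\]
Integrating by parts and passing to the limit, we get, with $J(t)=\iint f(t)v_1^2$,
\[
\iint f(t)\,(x-tv_1)^2\le\iint f_0\,x^2+t^2J(t)-2\int_0^t\tau J(\tau)\,d\tau .
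\]
As $J$ converges, the right side is $o(t^2)$. This proves (4).\ef

\section{Conservation laws for spherically symmetric flows}
In this section $f$ is a spherically symmetric solution of \eqref{reg}, and we use the notation introduced before Lemma \ref{rad}. The radial interaction functional controls $\fj$ only with a factor $\varrho^2$. The power $N$ was chosen so that the argument closes in spite of this loss.

\subsection{Virial and interaction estimates}
We start with the classical estimate of Morawetz type; compare \cite{lp}.

\begin{lem}\label{mor}
For all $d>0$,
\[
\int_0^T\!\!\iint f\,\frac{|v_\perp|^2}\varrho\,dxdvdt\lesssim1,\qquad\int_0^T\!\!\int_{\varrho\le d}\int f\,|v|^2\,dvdxdt\lesssim d .
\]
\end{lem}

\noindent{\bf Proof:}
The function $\varphi=x\cdot v\,(d^2+\varrho^2)^{-1/2}$ is a collision invariant, and $|\varphi|\le|v|$. Moreover
\[
\mathcal T\varphi=\frac{|v_\perp|^2}{(d^2+\varrho^2)^{1/2}}+\frac{d^2u^2}{(d^2+\varrho^2)^{3/2}} .
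\]
Formula \eqref{weak} gives the second estimate at once, and the first as $d\to0$.\ef

Next we compare a particle at $(x,v)$ with one at $(y,v_*)$ which is further from the centre. Write $\varrho_*=|y|$ and $u_*=v_*\cdot y/|y|$. Let $w(x,v)\ge0$ be one of the two weights used below, and set
\[
\mathcal B(t)=\int_{\varrho<\varrho_*}(u_*-u)\,w(x,v)\,f(t,x,v)f(t,y,v_*)\,dxdydvdv_* .
\]
We differentiate in time and use \eqref{flow}. There are three observations.
\begin{itemize}
\item The indicator function produces $\delta_0(\varrho_*-\varrho)(u_*-u)^2w$. By spherical symmetry, its integral against $f(t,y,v_*)dydv_*$ equals $4\pi\varrho^2w\int f(t,x,v_*)(z\cdot e)^2dv_*$.
\item The free streaming of $u_*$ contributes a nonnegative term, which we discard.
\item The collisions of the outer particle contribute nothing, because the weight is affine in $v_*$.
\end{itemize}
We obtain
\begin{equation}\label{rbony}
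\begin{aligned}
4\pi\int_0^T\!\!\int\varrho^2&\iint w\,(z\cdot e)^2ff_*\,dvdv_*dxdt\le\mathcal B(T)-\mathcal B(0)+\int|I(\varphi)|\,d\mu\\
&+\int_0^T\!\!\int_{\varrho<\varrho_*}\Big(w\frac{|v_\perp|^2}\varrho+|u_*-u|\,|\mathcal Tw|\Big)f(t,x,v)f(t,y,v_*).
\end{aligned}
\end{equation}
Here $\varphi=w\,(A_1-uA_0)$, and $A_i(t,x)=\iint_{\varrho_*>\varrho}u_*^i\,f(t,y,v_*)\,dydv_*$ satisfies $|A_i|\lesssim1$ for $i=0,1$.

\begin{lem}\label{plain}
We have $\displaystyle\int\varrho^2(1+\varrho^2)\,\fj\,d\mu\le C_T$.
\end{lem}

\noindent{\bf Proof:}
Take $w=1+\varrho^2$ in \eqref{rbony}. Then $\varphi$ is affine in $v$, so $I(\varphi)=0$. On $\{\varrho<\varrho_*\}$ we have
\begin{align*}
|u_*-u|\,w&\le|v|(1+\varrho_*^2)+(1+\varrho^2)|v_*|,\\
w\frac{|v_\perp|^2}\varrho+|u_*-u|\,|\mathcal Tw|&\le\frac{|v_\perp|^2}\varrho+3\varrho_*|v|^2+2|v|\,\varrho_*|v_*| .
\end{align*}
Each term is controlled by the mass, the energy, the second moment in $x$ and Lemma \ref{mor}.\ef

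\subsection{Gain of a third moment}
Define
\[
\mathcal C=\int\Gamma\fc\,d\mu,\qquad\mathcal M=\int_0^T\!\!\iint f\,\la v\ra\Big(\zeta'u^2+\zeta\frac{|v_\perp|^2}\varrho\Big)dxdvdt .
\]
Both are finite for a solution of \eqref{reg}.

\begin{prop}\label{propS}
We have $\mathcal C+\mathcal M\le C_T$.
\end{prop}

\noindent{\bf Proof:}

\noindent{\bf Step 1: Bound for $\mathcal M$ by $\mathcal C$.}
Use \eqref{weak} with $\varphi=\zeta u\la v\ra$. By \eqref{flow}, $\mathcal T\varphi$ is the weight in $\mathcal M$. Since $|\varphi|\le\la v\ra^2$ and $|\na_v^2\varphi|\lesssim\zeta\le\Gamma$, Theorem \ref{ub} gives
\begin{equation}\label{s1}
\mathcal M\lesssim1+\mathcal C .
\end{equation}

\medskip\noindent{\bf Step 2: Reduction to $\fj$.}
Use \eqref{weak} with the weight $P$ of Lemma \ref{rad}. It satisfies $\mathcal TP\le0$ and $-\frac N2|v|^2\le P\le|x\times v|^2$. By Theorem \ref{coc},
\[
\mathcal C\lesssim1+\iint f(0)\,|x\times v|^2dxdv+\int\Gamma\la r\ra^\gamma\fj\,d\mu+\int(\alpha\fd+\varrho^4\fj)\,d\mu .
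\]
With \eqref{H} and Lemma \ref{plain}, this becomes
\begin{equation}\label{s2}
\mathcal C\lesssim C_T+\int\Gamma\la r\ra^\gamma\fj\,d\mu .
\end{equation}
If $\gamma\le0$, then $\Gamma\la r\ra^\gamma\le\varrho^2$, and Lemma \ref{plain} finishes the proof.

\medskip\noindent{\bf Step 3: Hard potentials.}
Let $0<\gamma<1$ and $R\ge1$. In \eqref{rbony} we take
\[
w=\ell^N\la v\ra^\gamma\,\chi\big(\ell^N\la v\ra/R\big).
\]
On the support of $w$ we have $\la v\ra\ge R\ell^{-N}$. Since $N(1-\gamma)=2$, this gives $\ell^N\la v\ra^{\gamma-1}\le R^{\gamma-1}\zeta$. Consequently
\[
|\na_v^iw|\lesssim R^{\gamma-1}\zeta\la v\ra^{1-i}\quad(i=0,1,2),\qquad|\mathcal Tw|\lesssim R^{\gamma-1}\zeta'\,|u|\la v\ra .
\]
We bound the right side of \eqref{rbony} term by term.
\begin{itemize}
\item Since $w\le\la v\ra$, we have $|\mathcal B|\lesssim1$.
\item Since $|\na_v^2\varphi|\lesssim R^{\gamma-1}\zeta\le R^{\gamma-1}\Gamma$, Theorem \ref{ub} gives $\int|I(\varphi)|d\mu\lesssim R^{\gamma-1}\mathcal C$.
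\item The terms $w|v_\perp|^2/\varrho$ and $|u||\mathcal Tw|$ contribute $\lesssim R^{\gamma-1}\mathcal M$.
\item The term $|u_*||\mathcal Tw|\lesssim|v_*|\la v\ra^2$ contributes $\lesssim T$.
\end{itemize}
Where $\chi(\ell^N\la v\ra/R)<1$, we have $\ell^N\la v\ra^\gamma\le2R$. Hence
\[
\Gamma\la r\ra^\gamma\lesssim\varrho^2\ell^N\big(\la v\ra^\gamma+\la v_*\ra^\gamma\big)\le\varrho^2\big(w(x,v)+w(x,v_*)+4R\big).
\]
By the symmetry in $(v,v_*)$, by \eqref{rbony} and by Lemma \ref{plain},
\[
\int\Gamma\la r\ra^\gamma\fj\,d\mu\lesssim RC_T+R^{\gamma-1}(\mathcal C+\mathcal M).
\]
We combine this with \eqref{s1} and \eqref{s2}. Since $\gamma<1$, the last term is absorbed when $R$ is large.\ef

\subsection{Proof of Theorem \ref{spher}}
Again let $f_n$ denote the solutions of \eqref{reg} and $f$ their limit. On a compact set $\mathcal K\subset\R^3\setminus\{0\}$, the functions $\zeta'$, $\zeta/\varrho$ and $\Gamma$ are bounded from below by a positive constant. Proposition \ref{propS} therefore gives
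\begin{equation}\label{s3}
\int_0^T\!\!\int_{\mathcal K}\int f_n|v|^3\,dvdxdt+\int\one_{x\in\mathcal K}\,\fc\,d\mu\le C_{T,\mathcal K}.
\end{equation}
The first bound passes to the limit and yields \eqref{third}.

Let $0<d<R$ and $\Lambda\ge1$. By Lemma \ref{mor} and \eqref{s3},
\[
\int_0^T\!\!\int_{\varrho\le R}\int_{|v|\ge\Lambda}f_n|v|^2\,dvdxdt\lesssim d+\frac{C_{T,d,R}}\Lambda .
\]
The right side can be made arbitrarily small by choosing first $d$ and then $\Lambda$. The same bound holds for the intermediate limits $f^j$. Hence the momentum flux converges weakly in $L^1_{\rm loc}([0,\infty)\times\R^3)$, the origin included. This proves \eqref{mom}, and \eqref{mass} is immediate.

Finally, let $\psi\in C_c^\infty((0,T)\times(\R^3\setminus\{0\}))$. The second bound in \eqref{s3} shows that \eqref{loc} holds for this $\psi$. Pass to the limit with $L$ fixed, and then let $L\to\infty$. By \eqref{third} and dominated convergence, we obtain \eqref{ener} away from the origin.\ef

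\section{Appendix}
We derive the inequality used in Lemma \ref{pov}. A bar denotes the average over $\phi\in[0,2\pi]$.

\begin{prop}\label{circle}
Let $Y,Z_1,Z_2$ be vectors in a Euclidean space, let $Z(\phi)=Z_1\cos\phi+Z_2\sin\phi$, and let $\kappa\ge2$. Then
\[
\overline{|Y+Z|^\kappa}\le\Big(|Y|^2+(\kappa-1)\overline{|Z|^2}\Big)^{\kappa/2}.
\]
\end{prop}

\noindent{\bf Proof:}
For $\kappa=2$ this is an identity, so let $\kappa>2$. Let $\Pi_\rho$ be the Poisson operator on the circle, which multiplies $e^{ij\phi}$ by $\rho^{|j|}$. Weissler \cite{we} proved that, for the normalized measure,
\[
\|\Pi_\rho h\|_{L^\kappa}\le\|h\|_{L^2}\qquad\text{whenever }\rho^2\le(\kappa-1)^{-1}.
\]
Take $\rho=(\kappa-1)^{-1/2}$ and $h=Y+Z/\rho$, so that $\Pi_\rho h=Y+Z$. The Poisson kernel is positive, hence $|\Pi_\rho h|\le\Pi_\rho|h|$. Applying Weissler's inequality to the scalar function $|h|$, we find
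\[
\|Y+Z\|_{L^\kappa}^2\le\overline{|h|^2}=|Y|^2+(\kappa-1)\overline{|Z|^2},
\]
which is the claim.\ef

\end{document}
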